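\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Lemma}[Theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Remark}[Theorem]{Remark}
\newcommand{\D}{\mathrm{d}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Span}[1]{\operatorname{span}\{#1\}}
\newcommand{\lat}[1]{\langle #1\rangle}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cT}{\mathcal{T}}

\title{The Differential Cremona Group of the Plane:\\
Unique Factorization and Free Quotients}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Projective maps and one quadratic involution generate all birational
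transformations of the complex plane. In 1950, Ritt asked for a counterpart of
this theorem of Noether for birational transformations of two functions which
may involve derivatives. In control theory, these are the rational changes of
the flat output of a two-input system. We show that a transformation of order
$r$ factors uniquely into $2r$ elementary links between state representations,
but that there is no generation theorem of Noether's type. For every $r$, the
group maps onto a free group whose rank is the cardinality of the ground field,
and the kernel contains all transformations of order at most $r$ as well as all
transformations which preserve a fibration. The free generators are the images
of explicit Legendre transformations of higher order.
\end{abstract}

\noindent\emph{Key words:} differential Cremona group; flat outputs;
prolongations; groups acting on trees

\noindent\emph{2020 Mathematics Subject Classification:} 12H05; 14E07; 20E08; 93B25

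\section{Introduction}\label{sec:intro}

The study of birational transformations of the plane goes back to Cremona in
the 1860s. Their structure is described by the theorem of M.~Noether and
Castelnuovo: over an algebraically closed field, each of them is a product of
projective maps and the involution $(y,z)\mapsto(1/y,1/z)$. When $y$ and $z$
are functions of time, one may admit derivatives as well. A \emph{differential
Cremona transformation} of order $r$ is a substitution
\begin{equation}\label{eq:transformation}
 Y=\varphi\bigl(y,z,\dot y,\dot z,\dots,y^{(r)},z^{(r)}\bigr),\qquad
 Z=\psi\bigl(y,z,\dot y,\dot z,\dots,y^{(r)},z^{(r)}\bigr)
\end{equation}
with rational $\varphi$, $\psi$, whose inverse is also rational in $Y$, $Z$ and
their derivatives. In the list of open questions at the end of
\cite[Appendix]{Ritt}, Ritt gives the example
\begin{equation}\label{eq:ritt}
 Y=y\,\frac{\D}{\D t}\Bigl(\frac zy\Bigr),\qquad
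 Z=z\,\frac{\D}{\D t}\Bigl(\frac zy\Bigr)
\end{equation}
and asks whether the structure of such transformations is governed by a theorem
similar to Noether's. The question also arises for the flat systems of
\cite{FLMR}, since the rational flat outputs of a two-input system are related
to one another by transformations \eqref{eq:transformation}.

Three kinds of transformations are classical. The ordinary Cremona
transformations have order zero. Contact transformations, such as the Legendre
transformation
\begin{equation}\label{eq:legendre}
 Y=\dot z/\dot y,\qquad Z=y\dot z/\dot y-z,
\end{equation}
have order one. Finally, there are the transformations which preserve a
fibration over a differential curve, and which we call \emph{fibred}. They
include \eqref{eq:ritt} and all maps $(y,z)\mapsto(y,az+b)$, where $a\neq0$ and
$b$ depend on $y$ and any number of its derivatives. Ritt does not prescribe
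the form of an answer. A theorem of Noether's type would, however, have to
provide generators of small order, and it seems fair to admit the fibred
transformations in addition. We therefore consider the following generous
version of his question:
\begin{quote}
Is there an $r$ such that the fibred transformations and the transformations of
order at most $r$ generate the differential Cremona group?
\end{quote}

To our knowledge, this has remained open. Ritt's neighbouring question on
L\"uroth's theorem in two indeterminates was answered negatively in
\cite{Ollivier}. Many invertible transformations of curves of higher order are
constructed in \cite{TC}, and invertible linear differential operators are
described in \cite{Chetverikov}. For differential polynomial algebras in two
indeterminates, it is shown in \cite{DNU} that the tame automorphisms form an
amalgamated product, and that wild ones exist when there are at least two
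derivations. Chains of one-fold prolongations are an established tool for flat
two-input systems, see \cite{GKS2020,NRL}. In ordinary birational geometry,
Noether's theorem fails from dimension three on \cite{Hudson,Pan}, and Cremona
groups of higher rank have very large quotients \cite{BLZ,BSY}. The latter
results are the model for our main statement, but they concern function fields
of finite transcendence degree and do not apply here.

Our method resembles an idea of Gst\"ottner, Kolar and Sch\"oberl \cite{GKS},
developed for tracking control. They trade the original coordinates of a system
for derivatives of a flat output step by step. A dimension count determines the
outcome of the exchange, and the dependencies in the mixed coordinates are
triangular, so that they can be resolved one after the other. We carry out such
an exchange between \emph{two flat outputs}. The mixed coordinate systems then
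turn out to be canonical, because they are the vertices of a geodesic in a
tree. A composition of transformations can only pass through the intermediate
systems of its factors, and this yields an obstruction to generation.

We obtain three results, over an arbitrary ordinary differential field $K$ of
characteristic zero. First, a transformation of order $r$ factors in exactly
one reduced way into one-fold prolongations, and the number of factors is $2r$.
This is the positive part of the answer to Ritt's question. Second, we
determine the factorization of a family of Legendre transformations of higher
order, and prove that a single intermediate system remembers the member of the
family. Third, we deduce that the question displayed above has a negative
answer. In fact, every group of cardinality at most $|K|$ is a quotient of the
differential Cremona group, by a homomorphism which is trivial on all fibred
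transformations and on all transformations of a prescribed bounded order.

Section~\ref{sec:prelim} fixes the notation and introduces the tree. The
factorization is derived in Section~\ref{sec:factor} and is computed for
examples, including the higher Legendre transformations, in
Section~\ref{sec:examples}. Section~\ref{sec:quotient} contains the
construction of the free quotient, and Section~\ref{sec:continued} returns to
the examples.

\section{Preliminaries}\label{sec:prelim}

This section collects the algebraic objects attached to a pair of differential
indeterminates.

\subsection{Notation}

Let $K$ be an ordinary differential field of characteristic zero, for instance
$\mathbb C$ with the zero derivation, $\mathbb C(t)$, or a differentially
closed field. As in \cite{GKS}, the $k$-th derivative of $f$ is denoted by
$f_{[k]}$, and $f_{[0,k]}=(f,f_{[1]},\dots,f_{[k]})$. This tuple is empty for
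$k<0$. We also write $\dot f=f_{[1]}$.

Let $L=K\langle y,z\rangle$ be the field of rational functions in the
independent variables $y_{[i]}$, $z_{[i]}$, $i\ge0$. A \emph{flat output} is a
pair $(Y,Z)$ with $K\langle Y,Z\rangle=L$. Such a pair is differentially
independent, since $L$ has differential transcendence degree two. The
\emph{differential Cremona group} $\Gamma$ consists of the $K$-automorphisms of
$L$ which commute with the derivation. The map $g\mapsto(g(y),g(z))$ is a
bijection from $\Gamma$ onto the set of flat outputs. The \emph{order} $\ord g$
is the least $r$ with $g(y),g(z)\in K(y_{[0,r]},z_{[0,r]})$. We call $g$
\emph{fibred} if $g(E)=E$ for some differential field $K\subset E\subset L$ of
differential transcendence degree one over $K$.

\subsection{Lattices, the tree and state representations}

Let $\Omega$ be the $L$-vector space of K\"ahler differentials of $L$ over $K$.
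All spans are taken over $L$. In characteristic zero,
$\D f\in\Span{\D f_1,\dots,\D f_k}$ holds if and only if $f$ is algebraic over
$K(f_1,\dots,f_k)$. The rule $\partial(a\,\D f)=\dot a\,\D f+a\,\D\dot f$ makes
$\Omega$ a left module over the ring $\cD=L[\partial]$ of differential
operators, and this module is free with basis $\D y$, $\D z$. In particular,
$\dot f=0$ implies $\D f=0$ and hence $f\in K$. The ring $\cD$ is a left and
right principal ideal domain, its units are the nonzero elements of $L$, and
its finitely generated torsion-free modules are free, see \cite{Cohn}.

We embed $\cD$ in the skew field $\cQ=L((\partial^{-1}))$ of formal series
$\sum_{i\le k}a_i\partial^i$. The negative of the degree is a discrete
valuation on $\cQ$, with valuation ring $\cO=L[[\partial^{-1}]]$ and residue
field $L$. The set $\partial^k\cO=\cO\partial^k$ consists of the series of
degree at most $k$. Put
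\[
 V=\cQ\otimes_\cD\Omega=\cQ\,\D y\oplus\cQ\,\D z .
\]
A \emph{lattice} is a submodule $\lat{e_1,e_2}=\cO e_1\oplus\cO e_2$, where
$e_1$, $e_2$ is a $\cQ$-basis of $V$. Its \emph{class} is
$[\Lambda]=\{\partial^k\Lambda:k\in\mathbb Z\}$. We use the following result,
which does not require the valued field to be commutative.

\begin{Lemma}[{\cite[Chapter~II, Section~1.1]{Serre}}]\label{lem:tree}
Any two lattices can be written as $\Lambda=\lat{e_1,e_2}$ and
$\Lambda'=\lat{\partial^ae_1,\partial^be_2}$ with a suitable basis $e_1$, $e_2$
and integers $a$, $b$. The number $|a-b|$ depends only on the two classes. The
graph $\cT$ whose vertices are the classes, with an edge whenever $|a-b|=1$, is
a tree, and $\dist([\Lambda],[\Lambda'])=|a-b|$.
\end{Lemma}

An element $g\in\Gamma$ acts on the coefficients of the series in $\cQ$, and on
$\Omega$ by $g(a\,\D f)=g(a)\,\D g(f)$. This gives a semilinear action on $V$
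which commutes with $\partial$, and hence an action on $\cT$. As base point we
take
\[
 \Lambda_0=\lat{\D y,\D z},\qquad o=[\Lambda_0].
\]
Thus $go$ is the class of $\lat{\D g(y),\D g(z)}$. To a lattice $\Lambda$ we
attach a vector space, its dimension, and a subfield of $L$:
\[
 W(\Lambda)=\Omega\cap\Lambda,\qquad n(\Lambda)=\dim_LW(\Lambda),\qquad
 F(\Lambda)=\{f\in L:\D f\in\Lambda\}.
\]
These satisfy $W(g\Lambda)=gW(\Lambda)$, $n(g\Lambda)=n(\Lambda)$ and
$F(g\Lambda)=gF(\Lambda)$. Therefore the following notions are
$\Gamma$-invariant.

\begin{Definition}
A lattice $\Lambda$ is \emph{integrable} if $W(\Lambda)$ is spanned by the
differentials of elements of $F(\Lambda)$. A vertex $[\Lambda]$ is
\emph{realizable} if $\partial^k\Lambda$ is integrable for all large $k$. An
edge between realizable vertices is a \emph{link}. If a realizable vertex
contains non-integrable lattices, the largest of them is its \emph{critical
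lattice}. The \emph{gap} $h(v)$ of a vertex $v$ is the number of lattices
$\Lambda\in v$ with $n(\partial\Lambda)=n(\Lambda)+1$.
\end{Definition}

\begin{Lemma}\label{lem:basic}
Let $\omega_1$, $\omega_2$ be a $\cD$-basis of $\Omega$.
\begin{enumerate}
\item[$(1)$] For $\Lambda=\lat{\partial^a\omega_1,\partial^b\omega_2}$, the
forms $\partial^i\omega_1$, $0\le i\le a$, and $\partial^j\omega_2$,
$0\le j\le b$, are a basis of $W(\Lambda)$. Moreover,
$h([\Lambda])=|a-b|\le\dist([\Lambda],o)$.
\item[$(2)$] Let $\pi\colon V=\Omega\oplus\partial^{-1}\Lambda_0\to\Omega$ be
the projection. Every lattice $\Lambda\supset\partial^{-1}\Lambda_0$ satisfies
$W(\Lambda)=\pi(\Lambda)\cong\Lambda/\partial^{-1}\Lambda_0$.
\end{enumerate}
\end{Lemma}

\begin{proof}
The basis of $W(\Lambda)$ is obtained by intersecting $\cD$ with
$\cO\partial^a$ and with $\cO\partial^b$, and the value of the gap follows by
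counting. Let $r=\dist([\Lambda],o)$. After adding the same integer to $a$ and
$b$, we have $\partial^{-r}\Lambda_0\subset\Lambda\subset\Lambda_0$. Then
$W(\partial^{-1}\Lambda)=0$, which gives $a,b\le0$. Furthermore,
$W(\partial^r\Lambda)$ contains $\D y$ and $\D z$, so it generates $\Omega$
over $\cD$, which gives $a,b\ge-r$. Hence $|a-b|\le r$. Part (2) follows from
$\cQ=\cD\oplus\partial^{-1}\cO$.
\end{proof}

A vertex is called \emph{linear} if it is the class of
$\lat{\partial^a\D Y,\partial^b\D Z}$ for some flat output $(Y,Z)$. By
Lemma~\ref{lem:basic}(1), all lattices of a linear vertex are integrable.

\begin{Remark}\label{rem:states}
A realizable vertex $[\Lambda]$ is a classical state representation of $L$, up
to static feedback and the prolongation of both inputs. Indeed, put
$X_k=F(\partial^k\Lambda)$ with $k$ large. By Lemma~\ref{lem:basic}(2), the
extension $X_{k+1}/X_k$ has transcendence degree two. Let $\xi$ be a
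transcendence basis of $X_k/K$, and let $u=(u^1,u^2)$ be one of $X_{k+1}/X_k$.
Since $\partial$ maps each quotient $\partial^{i+1}\Lambda/\partial^i\Lambda$
bijectively onto the next one, the pair $u_{[i]}$ is a transcendence basis of
$X_{k+i+1}/X_{k+i}$. Moreover, $\dot\xi$ lies in $X_{k+1}$, so that
$\dot\xi=f(\xi,u)$ with an algebraic function $f$. A link corresponds to
lattices $\Lambda\subset\Lambda'\subset\partial\Lambda$, and
$F(\partial^k\Lambda')$ lies between $X_k$ and $X_{k+1}$ with transcendence
degree one over $X_k$. Passing along a link thus turns one transformed input
into a state. In other words, it is a one-fold prolongation.
\end{Remark}

\section{Factorization of differential Cremona transformations}\label{sec:factor}

We now exchange the derivatives of one flat output for those of another, one at
a time. The next theorem states that there is only one reduced way of doing so,
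and it identifies the intermediate states.

\begin{Theorem}\label{thm:factor}
Let $g\in\Gamma$ have order $r$, and put $(Y,Z)=(g(y),g(z))$. Then
$\dist(o,go)=2r$, and all vertices of the geodesic from $o$ to $go$ are
realizable. For $0\le j\le 2r$ and $k\ge 2r$, the $j$-th vertex contains an
integrable lattice whose field is the algebraic closure in $L$ of
\begin{equation}\label{eq:mixed}
 K\bigl(y_{[0,k]},z_{[0,k]},Y_{[0,k-r+j]},Z_{[0,k-r+j]}\bigr).
\end{equation}
This geodesic is the only chain of links from $o$ to $go$ in which no link is
followed by its inverse.
\end{Theorem}

The proof rests on a dimension count which plays the role of the identity
$|\kappa|=n$ in \cite{GKS}.

\begin{proof}
By Lemma~\ref{lem:tree}, we can write $\Lambda_0=\lat{e_1,e_2}$ and
$\Lambda_1:=g\Lambda_0=\lat{\partial^ae_1,\partial^be_2}$ with $a\ge b$. Here
$a$ is the least integer with $\Lambda_1\subset\partial^a\Lambda_0$, so $a=r$.
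For large $k$, Lemma~\ref{lem:basic}(2) gives
\[
 (k+a+1)+(k+b+1)=n(\partial^k\Lambda_1)=n(\partial^k\Lambda_0)=2(k+1).
\]
Hence $b=-r$, and the distance is $2r$. The $j$-th vertex of the geodesic is
the class of
\[
 \lat{\partial^je_1,e_2}=\Lambda_0+\partial^{j-r}\Lambda_1 .
\]
For $k\ge2r$, both $\partial^k\Lambda_0$ and $\partial^{k-r+j}\Lambda_1$
contain $\partial^{-1}\Lambda_0$. Since $\pi$ is additive, we obtain
\[
 W\bigl(\partial^k\Lambda_0+\partial^{k-r+j}\Lambda_1\bigr)
 =W(\partial^k\Lambda_0)+W(\partial^{k-r+j}\Lambda_1).
\]
The right-hand side is spanned by the differentials of the generators of
\eqref{eq:mixed}. This proves integrability and determines the field.
Uniqueness holds because $\cT$ is a tree.
\end{proof}

\begin{Corollary}\label{cor:graph}
The group $\Gamma$ is the fundamental group of a graph of groups whose vertex
groups are groups of static symmetries of state representations of $L$. The
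group at the base vertex is the ordinary Cremona group
$\operatorname{Aut}_KK(y,z)$.
\end{Corollary}

\begin{proof}
The union of the geodesics from $o$ to the vertices $go$ is a
$\Gamma$-invariant subtree with realizable vertices. All distances
$\dist(o,go)$ are even, so no edge is inverted, and the structure theorem of
\cite[Chapter~I, Section~5.4]{Serre} applies. If $g$ fixes $[\Lambda]$, then
$g\Lambda=\Lambda$, because $n(\partial^k\Lambda)$ is preserved and is strictly
increasing for large $k$. Hence $g$ preserves the fields $X_k$ of
Remark~\ref{rem:states}. For $\Lambda_0$ this means that $g$ preserves
$K(y,z)$. Conversely, every $K$-automorphism of $K(y,z)$ extends uniquely to an
element of $\Gamma$, and this element fixes $o$.
\end{proof}

Fibred transformations may have any order. Nevertheless, each of them is a
static symmetry of some state representation, as the following lemma shows.

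\begin{Lemma}\label{lem:fibred}
Every fibred $g\in\Gamma$ fixes a vertex of the subtree used in
Corollary~\ref{cor:graph}.
\end{Lemma}

\begin{proof}
Let $g(E)=E$, and let $f\in E$ be differentially transcendental over $K$. Every
element of $E$ is differentially algebraic over $K\langle f\rangle$, so its
differential lies in $\cQ\,\D f$. Thus $M=\Omega\cap\cQ\,\D f$ is a
$g$-invariant $\cD$-submodule of rank one, and $\Omega/M$ is torsion-free.
Consequently, $\Omega$ has a $\cD$-basis $\omega_1$, $\omega_2$ with
$M=\cD\omega_1$. Generators of a free module of rank one differ by a unit, so
\[
 g\omega_1=a\omega_1,\qquad g\omega_2=b\omega_2+P\omega_1
\]
with nonzero $a,b\in L$ and $P\in\cD$. For $k\ge\deg P$, the lattice
$\lat{\partial^k\omega_1,\omega_2}$ is therefore fixed by $g$. The vertex of
the invariant subtree which is closest to its class is fixed as well.
\end{proof}

\section{Examples}\label{sec:examples}

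We first apply Theorem~\ref{thm:factor} to the two transformations of the
introduction. We then treat the family on which the main result is based.

\subsection{Two transformations of order one}

In Ritt's example \eqref{eq:ritt}, put $s=z/y$. Then $Y=y\dot s$ and $Z=sY$, so
the transformation preserves $K\langle s\rangle$. There are two links, and the
middle vertex is the class of
$\lat{\partial\D s,\D y}=\lat{\partial\D s,\D Y}$. This is the linear system
with the state $(s,\dot s,y)$.

The Legendre transformation \eqref{eq:legendre} also consists of two links.
With $x=\dot z/\dot y$, the middle vertex is the system $\dot z=x\dot y$ with
the state $(x,y,z)$ and the input $(\dot x,\dot y)$. It is not linear. Its
critical lattice meets $\Omega$ in the line spanned by the contact form
$\D z-x\,\D y$. This is the case $N=1$, $c=0$ of the following construction.

\subsection{Legendre transformations of higher order}\label{subsec:legendre}

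Fix an odd integer $N\ge1$ and an element $c\in K$. We consider the equation
\begin{equation}\label{eq:system}
 \dot z=x\,(y_{[N]}+cy)
\end{equation}
and move the derivatives from $y$ to $x$ by integration by parts. For $c=0$,
the intermediate equations are the flat systems of an example in \cite{MMR},
which is also discussed in \cite{GKS2023}.

\emph{Step $1$: the transformation.} Put $\alpha=y_{[N]}+cy$,
$x=\dot z/\alpha$ and $\beta=x_{[N]}-cx$. Since $L$ is differentially algebraic
over $K\langle x,y\rangle$, the elements $x$ and $y$ are differentially
independent, and $\beta\ne0$. For $0\le j\le N$, induction on $j$ shows that
\begin{equation}\label{eq:zj}
 z_j=z-\sum_{i=0}^{j-1}(-1)^ix_{[i]}y_{[N-1-i]}
 \qquad\text{satisfies}\qquad
 \dot z_j=cxy+(-1)^jx_{[j]}y_{[N-j]} .
\end{equation}
With $w=-z_N$, we obtain
\begin{equation}\label{eq:symmetry}
 \dot w=y\,(x_{[N]}-cx),\qquad z+w=\sum_{i=0}^{N-1}(-1)^ix_{[i]}y_{[N-1-i]} .
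\end{equation}
Thus $y$ and $z$ can be recovered from $x$ and $w$, and $(x,w)$ is a flat
output. We define $\ell_{N,c}\in\Gamma$ by
\[
 \ell_{N,c}(y)=x,\qquad \ell_{N,c}(z)=w .
\]
Its order is $2N-1$, because of the term $x_{[N-1]}y$ in $w$. Since $N$ is odd,
the sum in \eqref{eq:symmetry} is symmetric in $x$ and $y$. Hence $\ell_{N,c}$
maps the elements $x$, $y$, $z$, $w$ formed with the parameter $-c$ to the
elements $y$, $x$, $w$, $z$ formed with the parameter $c$. In particular,
$\ell_{N,c}^{-1}=\ell_{N,-c}$.

\emph{Step $2$: the mixed coordinates.} Consider the form
\begin{equation}\label{eq:theta}
 \theta=\D z-\sum_{i=0}^{N-1}(-1)^ix_{[i]}\,\D y_{[N-1-i]}
 =-\D w+\sum_{i=0}^{N-1}(-1)^iy_{[N-1-i]}\,\D x_{[i]} .
\end{equation}
The second expression shows that $\D x$, $\theta$ is a $\cD$-basis of $\Omega$.
Applying $\partial$ to the first expression, the sum telescopes, and
\eqref{eq:system} gives
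\begin{equation}\label{eq:dtheta}
 \partial\theta=\alpha\,\D x-\beta\,\D y .
\end{equation}
Hence $\D x$, $\D y$ is a $\cQ$-basis of $V$. For integers $p$, $q$, let
\[
 \Lambda(p,q)=\lat{\partial^p\D x,\partial^q\D y},\qquad
 v_{p-q}=[\Lambda(p,q)] .
\]
We write $v_s^{N,c}$ when the parameters matter. The symmetry of Step~1 gives
\begin{equation}\label{eq:reflection}
 v_{-s}^{N,c}=\ell_{N,c}\,v_s^{N,-c},
\end{equation}
so it suffices to study $p\ge q$. In this range, \eqref{eq:dtheta} yields
\begin{equation}\label{eq:split}
 \Lambda(p,q)=\lat{\partial^p\D x,\partial^{q+1}\theta} .
\end{equation}

\begin{Lemma}\label{lem:fields}
Let $p\ge q$ and $\Lambda=\Lambda(p,q)$. Then $h(v_{p-q})=|p-q-1|$, and the
following holds.
\begin{enumerate}
\item[$(1)$] If $q\le-2$, then $\Lambda$ is integrable and
$F(\Lambda)=K(x_{[0,p]})$.
\item[$(2)$] If $q\ge-1$, then $\theta$, $\D x_{[0,p]}$, $\D y_{[0,q]}$ is a
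basis of $W(\Lambda)$, so that $n(\Lambda)=p+q+3$.
\item[$(3)$] If $q\ge-1$ and $p+q\ge N-2$, then $\Lambda$ is integrable.
\item[$(4)$] If $q\ge-1$ and $p+q\le N-3$, then $\Lambda$ is not integrable and
$F(\Lambda)=K(x_{[0,p]},y_{[0,q]})$.
\end{enumerate}
\end{Lemma}

\begin{proof}
The gap and a basis of $W(\Lambda)$ are given by \eqref{eq:split} and
Lemma~\ref{lem:basic}(1). For $q\ge-1$, equation \eqref{eq:dtheta} allows us to
replace $\partial\theta,\dots,\partial^{q+1}\theta$ in this basis by
$\D y,\dots,\D y_{[q]}$, which proves (2). Letting $p=q$ grow, we see that
$\theta$ and all $\D x_{[i]}$, $\D y_{[i]}$ form a basis of $\Omega$. Therefore
$z$ and all $x_{[i]}$, $y_{[i]}$ are algebraically independent. They generate
$L$ by \eqref{eq:system}, so every subset of them generates a subfield which is
algebraically closed in $L$. Since $W(\Lambda)=\Span{\D x_{[0,p]}}$ for
$q\le-2$, this proves (1).

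In case (3), choose $0\le j\le N$ with $j\le p+1$ and $N-j\le q+1$. By
\eqref{eq:zj}, we have $\D\dot z_j\in\partial\Lambda$, and thus
$z_j\in F(\Lambda)$. So $F(\Lambda)$ contains the $p+q+3$ algebraically
independent elements $z_j$, $x_{[0,p]}$, $y_{[0,q]}$.

In case (4), let $f\in F(\Lambda)$, and let $a$ be the coefficient of $\theta$
in $\D f$ with respect to the basis (2). From $\D(\D f)=0$ it follows that
$a\,\D\theta$ lies in the exterior ideal generated by this basis. However,
\[
 \D\theta=-\sum_{i=0}^{N-1}(-1)^i\,\D x_{[i]}\wedge\D y_{[N-1-i]},
\]
and the term with $i=p+1$ is not in the ideal, because $N-2-p>q$. Hence $a=0$.
So $f$ is algebraic over $K(x_{[0,p]},y_{[0,q]})$ and belongs to this field.
\end{proof}

\emph{Step $3$: the chain of links.} By \eqref{eq:theta} and \eqref{eq:split},
we have $\Lambda(N-1,-1)=\lat{\partial^{N-1}\D x,\D w}$. Together with
\eqref{eq:reflection}, this gives the following walk from $o$ to $\ell_{N,c}o$:
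\begin{equation}\label{eq:walk}
\begin{gathered}
 [\lat{\D y,\D z}],\ [\lat{\partial\D y,\D z}],\ \dots,\
 [\lat{\partial^{N-1}\D y,\D z}]=v_{-N},\\
 v_{-N+1},\ \dots,\ v_{N-1},\\
 v_N=[\lat{\partial^{N-1}\D x,\D w}],\ \dots,\
 [\lat{\partial\D x,\D w}],\ [\lat{\D x,\D w}].
\end{gathered}
\end{equation}
Its length is $4N-2=2\ord\ell_{N,c}$, so it is the chain of
Theorem~\ref{thm:factor}. The vertices in the first and the last line are
linear. For $0\le s\le N-1$, Lemma~\ref{lem:fields} shows that $v_s$ has a
critical lattice $\Lambda$, and that
\begin{equation}\label{eq:critical}
 n(\Lambda)=N\quad\text{for even }s,\qquad
 n(\Lambda)=N-1\quad\text{for odd }s .
\end{equation}

\section{Free quotients of the differential Cremona group}\label{sec:quotient}

The plan is to record how often, and in which direction, the chain of links of
a transformation passes through certain intermediate systems. For odd $N\ge7$
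and $c\in K$, we single out the vertex
\[
 u_{N,c}=v_{N-3}^{N,c} .
\]
Its gap is $N-4$, and its critical lattice is $\Lambda(N-3,0)$. The next lemma
shows that the $\Gamma$-orbit of this vertex determines both parameters. The
reason is that any equivalence has to be triangular.

\begin{Lemma}\label{lem:rigid}
Let $N\ge7$ and $M\ge1$ be odd, let $c,\tilde c\in K$, and let
$0\le s\le M-1$. If $\gamma u_{N,c}=v_s^{M,\tilde c}$ for some
$\gamma\in\Gamma$, then $M=N$, $s=N-3$ and $\tilde c=c$.
\end{Lemma}

\begin{proof}
The element $\gamma$ maps the critical lattice to the critical lattice. Since
$M$ and $N$ are odd, \eqref{eq:critical} gives $M=N$. A comparison of the gaps
gives $|s-1|=N-4\ge3$, so $s=N-3$.

We mark the objects formed with $\tilde c$ by a tilde. Note that $y$ is the
same element of $L$ for both parameters. Since $\gamma$ commutes with
$\partial$, we have $\gamma\Lambda(p,q)=\tilde\Lambda(p,q)$ whenever
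$p-q=N-3$. Put $X=\gamma(x)$ and $Y=\gamma(y)$. Lemma~\ref{lem:fields}, applied
to $(p,q)=(0,3-N)$, $(N-4,-1)$ and $(N-3,0)$, yields the triangular relations
\begin{align*}
 X&\in K(\tilde x),\\
 \gamma\theta&=\kappa\tilde\theta+\eta,\qquad \kappa\in L,\quad
   \eta\in\Span{\D\tilde x_{[0,N-4]}},\\
 Y&\in K(\tilde x_{[0,N-3]},y).
\end{align*}
Write $\D X=\mu\,\D\tilde x$, where $\mu\ne0$. Then $\gamma$ maps
$\Span{\D x_{[0,N-4]}}$ onto $\Span{\D\tilde x_{[0,N-4]}}$. Since $\theta$ is
not in the first of these spaces, we have $\kappa\ne0$.

Applying $\partial$ to the second relation and using \eqref{eq:dtheta}, we get
\[
 \gamma(\alpha)\,\D X-\gamma(\beta)\,\D Y
 =\dot\kappa\,\tilde\theta
  +\kappa\bigl(\tilde\alpha\,\D\tilde x-\tilde\beta\,\D y\bigr)+\partial\eta .
\]
We compare coefficients in the basis $\tilde\theta$, $\D\tilde x_{[i]}$,
$\D y_{[i]}$ of $\Omega$. The coefficient of $\tilde\theta$ gives
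$\dot\kappa=0$, so $\kappa\in K$. The coefficient of $\D y$ gives
$\gamma(\beta)\,Y_y=\kappa\tilde\beta$, where $Y_y$ denotes the partial
derivative of $Y\in K(\tilde x_{[0,N-3]},y)$ with respect to $y$. In
particular, $Y_y\ne0$, and
\[
 X_{[N]}-cX=\rho\,\bigl(\tilde x_{[N]}-\tilde c\tilde x\bigr),\qquad
 \rho=\kappa/Y_y\in K(\tilde x_{[0,N-3]},y).
\]
The differential of this identity reads
\[
 \sum_{i=0}^N\binom Ni\mu_{[N-i]}\,\D\tilde x_{[i]}-c\mu\,\D\tilde x
 =\tilde\beta\,\D\rho
  +\rho\,\bigl(\D\tilde x_{[N]}-\tilde c\,\D\tilde x\bigr).
\]
The form $\D\rho$ involves neither $\D\tilde x_{[N]}$ nor $\D\tilde x_{[N-1]}$.
The coefficients of these two forms therefore give $\mu=\rho$ and $N\dot\mu=0$.
Thus $\rho=\mu$ is a constant and $\D\rho=0$. Finally, the coefficient of
$\D\tilde x$ gives $c\mu=\tilde c\mu$, and hence $c=\tilde c$.
\end{proof}

Choose a set $S\subset K\setminus\{0\}$ which contains exactly one element of
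each pair $\{c,-c\}$. Let $I$ be the set of pairs $(N,c)$ with odd $N\ge7$ and
$c\in S$, and let $\mathbb F$ be the free group with the basis $t_{N,c}$,
$(N,c)\in I$. We can now state the main result.

\begin{Theorem}\label{thm:main}
There exists a homomorphism $\Phi\colon\Gamma\to\mathbb F$ with the following
properties.
\begin{enumerate}
\item[$(1)$] $\Phi(\ell_{N,c})=t_{N,c}$ for all $(N,c)\in I$. In particular,
$\Phi$ is surjective.
\item[$(2)$] $\Phi(g)=1$ whenever $g$ fixes a vertex of $\cT$. This applies to
all ordinary Cremona transformations and to all fibred transformations.
\item[$(3)$] If $\ord g\le r$, then $\Phi(g)$ is a word in the generators
$t_{N,c}$ with $N\le r+4$.
\end{enumerate}
\end{Theorem}

The homomorphism is the standard map of Bass--Serre theory to the fundamental
group of the quotient graph, followed by a projection. We construct it
directly.

\begin{proof}
We first claim that, for $(N,c)\in I$, the orbit $\Gamma u_{N,c}$ meets the
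walk \eqref{eq:walk} with parameters $(M,\tilde c)\in I$ only if
$(M,\tilde c)=(N,c)$, and then only at the position $v_{N-3}$. The orbit
contains no linear vertex, since $u_{N,c}$ has a non-integrable lattice. For
the vertices $v_s^{M,\tilde c}$ with $0\le s\le M-1$, the claim is
Lemma~\ref{lem:rigid}. If $v_{-s}^{M,\tilde c}$ with $1\le s\le M-1$ were in
the orbit, then \eqref{eq:reflection} and Lemma~\ref{lem:rigid} would give
$c=-\tilde c$, which contradicts the choice of $S$. This proves the claim.

Let $\varepsilon_{N,c}$ be the oriented edge from $v_{N-4}^{N,c}$ to $u_{N,c}$.
By the claim, the orbits of the edges $\varepsilon_{N,c}$, $(N,c)\in I$, and of
their reverses are pairwise distinct. We label an oriented edge of $\cT$ by
$t_{N,c}$ if it lies in $\Gamma\varepsilon_{N,c}$, by $t_{N,c}^{-1}$ if its
reverse lies in $\Gamma\varepsilon_{N,c}$, and by $1$ otherwise. For vertices
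$v$, $v'$, let $\lambda(v,v')$ be the product of the labels along a walk from
$v$ to $v'$. Since $\cT$ is a tree and opposite edges carry inverse labels,
this product does not depend on the walk. Furthermore,
\[
 \lambda(v,v'')=\lambda(v,v')\lambda(v',v''),\qquad
 \lambda(gv,gv')=\lambda(v,v').
\]
Hence $\Phi(g)=\lambda(o,go)$ satisfies
$\Phi(gg')=\lambda(o,go)\lambda(go,gg'o)=\Phi(g)\Phi(g')$.

(1) We evaluate $\Phi(\ell_{N,c})$ along the walk \eqref{eq:walk}. By the
claim, only the two edges at $v_{N-3}$ can carry a non-trivial label, and this
label can only be $t_{N,c}^{\pm1}$. The first of them is $\varepsilon_{N,c}$.
The second leads from $v_{N-3}$ to $v_{N-2}$. It is not in
$\Gamma\varepsilon_{N,c}$, because $v_{N-2}\notin\Gamma u_{N,c}$. Its reverse
is not in $\Gamma\varepsilon_{N,c}$ either, because $h(v_{N-2})=N-3$ differs
from $h(v_{N-4})=N-5$. Thus $\Phi(\ell_{N,c})=t_{N,c}$.

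(2) If $gv=v$, then
$\Phi(g)=\lambda(o,v)\lambda(gv,go)=\lambda(o,v)\lambda(v,o)=1$. The second
assertion follows from Corollary~\ref{cor:graph} and Lemma~\ref{lem:fibred}.

(3) Suppose that $t_{N,c}^{\pm1}$ occurs as a label on the geodesic from $o$ to
$go$. Then this geodesic contains a vertex of $\Gamma u_{N,c}$. By
Theorem~\ref{thm:factor}, this vertex has distance at most $r$ from $o$ or from
$go$. After applying $g^{-1}$ in the second case, we find a vertex of
$\Gamma u_{N,c}$ at distance at most $r$ from $o$. By \eqref{eq:split}, and
since $\Gamma$ maps $\cD$-bases of $\Omega$ to $\cD$-bases,
Lemma~\ref{lem:basic}(1) applies to this vertex. It gives $N-4\le r$.
\end{proof}

The theorem answers the question of the introduction.

\begin{Corollary}\label{cor:main}
For $r\ge0$, let $\Gamma_r$ be the normal subgroup of $\Gamma$ generated by all
transformations of order at most $r$, all fibred transformations and all
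torsion elements. Then $\Gamma/\Gamma_r$ maps onto a free group of rank $|K|$.
Consequently:
\begin{enumerate}
\item[$(1)$] $\Gamma_r\ne\Gamma$ for every $r$, and at least $|K|$ further
elements are needed to generate $\Gamma$.
\item[$(2)$] Every group of cardinality at most $|K|$ is a quotient of
$\Gamma/\Gamma_r$. In particular, $\Gamma$ is neither simple nor perfect.
\end{enumerate}
\end{Corollary}

\begin{proof}
Compose $\Phi$ with the projection which sends the generators $t_{N,c}$ with
$N\le r+4$ to $1$. The image is free on the remaining generators, and there are
$|K|$ of them because $K$ is infinite. The kernel contains $\Gamma_r$ by
Theorem~\ref{thm:main} and because free groups are torsion-free. A free group
of infinite rank $|K|$ cannot be generated by fewer than $|K|$ elements, and it
maps onto every group of cardinality at most $|K|$.
\end{proof}

\begin{Remark}
No assumption on $K$ has been made. The corollary holds for $K=\mathbb C$ and
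for differentially closed fields, where Noether's theorem is valid for the
transformations of order zero. The failure is thus caused by the derivatives
alone.
\end{Remark}

\section{Examples continued}\label{sec:continued}

Ritt's example \eqref{eq:ritt} and the classical Legendre transformation
\eqref{eq:legendre} have order one, so both lie in the kernel of $\Phi$. In
contrast, let $N\ge7$ be odd and $c\ne0$. The change of flat output
\[
 Y=\frac{\dot z}{y_{[N]}+cy},\qquad
 Z=-z+\sum_{i=0}^{N-1}(-1)^iY_{[i]}\,y_{[N-1-i]}
\]
is $\ell_{N,c}$, and its image under $\Phi$ is $t_{N,c}$ or $t_{N,-c}^{-1}$. By
Theorem~\ref{thm:main}, it cannot be composed of fibred transformations and
transformations of order at most $N-5$, however many factors are used.
Moreover, $t_{N,c}\mapsto\ell_{N,c}$ is a section of $\Phi$. The
transformations $\ell_{N,c}$, $(N,c)\in I$, therefore generate a free subgroup
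of $\Gamma$ freely, and $\Gamma\cong\ker\Phi\rtimes\mathbb F$.

\section{Conclusions}

Ritt's question on differential Cremona transformations of two functions has an
answer in two parts. Every transformation has a unique reduced factorization
into one-fold prolongations, whose length is twice its order, and this exhibits
the group as the fundamental group of a graph of groups. On the other hand,
this graph has too many independent cycles for a generation theorem of
Noether's type to hold, even if all fibred transformations are admitted as
generators. We have not classified the vertices of the graph, and we make no
claim about the subgroup of polynomial automorphisms. For three or more
indeterminates, the results apply to the transformations which fix all but two
of them, since the others can be absorbed into $K$. For the full group, the
tree has to be replaced by a building of higher dimension, and we do not know
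whether the transformations $\ell_{N,c}$ then become products of simpler ones.

\end{document}
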